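# The ribbon genus of a knot can exceed its slice genus

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a knot $K\subset S^3$, consider the least genus of a connected oriented surface in $B^4$ bounded by $K$. Write

- $g_4(K)$ if the surface must be smooth;
- $g_r(K)$ if it must be *ribbon*, that is, smooth with no local maxima of the radius;
- $g_4^{top}(K)$ if it must be locally flat;
- $g_{hr}(K)$ if it must be *homotopy-ribbon*, that is, locally flat with $\pi_1(S^3\setminus K)$ surjecting onto the group of its complement.

Thus $g_4^{top}\le g_4\le g_r$ and $g_4^{top}\le g_{hr}\le g_r$. Fox's slice–ribbon problem asks whether $g_4=0$ implies $g_r=0$. Its general form asks whether $g_4=g_r$ for all knots, and the topological analogue asks whether $g_4^{top}=g_{hr}$. We show that both equalities fail.

**Theorem.** *There is an integer $k\ge2$ with the following property. For every knot $K_*$, of Seifert genus $h$, and every $N\geq 1$, there is a knot $K'$ algebraically concordant to $K_*$ such that*
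$$g_4(K')\le Nk-N+h,\qquad g_{hr}(K')\ge Nk-h .$$
*In particular, $g_r-g_4$ and $g_{hr}-g_4^{top}$ are unbounded on every algebraic concordance class.*

The theorem does not settle the genus zero problem. The integer $k$ comes from a compactness argument, and I have not estimated it.

**Previous results.** The equality $g_4=g_r$ holds for quasipositive knots (Rudolph, using Kronheimer–Mrowka). Slice implies ribbon for two-bridge knots (Lisca) and odd three-strand pretzel knots (Greene–Jabuka). Casson–Gordon and Friedl found ribbon obstructions that are formally stronger than the corresponding slice obstructions. Gompf–Scharlemann–Thompson proposed potential counterexamples. To my knowledge, no knot was known to violate either equality, although I could not run a literature search.

**Method and credit.** The starting point is T. Kim's construction of non-concordant knots with the same Seifert form, which builds on Cochran–Orr–Teichner and Cochran–Teichner. There, duality forces a representation to survive in a 4-manifold, and satellite operations with rapidly growing signatures obstruct every possible survivor. We perform these operations along annuli, as in work of Cochran–Davis and J. Park. Lemma 3.2 uses the standard Borromean move.

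The new point concerns divisibility. A surface of small genus yields an affine representation of its group. For a homotopy-ribbon surface, this can be normalized so that its restriction to the knot group is nonabelian modulo 3. For a general surface, the restriction may be divisible by 3. We build a surface with annuli in its complement that detect the difference.

## 2. Affine colourings

Let $\mathcal A$ be the compact group of maps $f(z)=\mu z+c$ with $\mu\in\mathbb Z_3^\times$ and $c\in\mathbb Z_3$, where $\mathbb Z_3$ denotes the 3-adic integers. Call $\mu$ the *multiplier*, and put
$$\|f\|=\max(|\mu-1|,|c|).$$
Then $f$ is trivial in $Q_r=\mathrm{Aff}(\mathbb Z/3^r)$ exactly when $\|f\|\le3^{-r}$. So $\|\cdot\|$ is invariant under conjugation and inversion. If $\mu\neq1$ and $p\in\mathbb Q_3$ is the fixed point of $f$, then $\|f\|=|1-\mu|\max(1,|p|)$.

Throughout, $\lambda\in\{2,\frac12\}$. Links and surfaces are co-oriented, and "meridian" means positive meridian. A *$\lambda$-colouring* of a group with distinguished meridians is a homomorphism to $\mathcal A$ giving every meridian multiplier $\lambda$. It is *primitive* if two meridians have different images in $Q_1$.

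For a finitely generated group, the colourings form a compact space. The primitive ones form a closed subset, since primitivity depends only on the images of the generators in $Q_1$.

**Lemma 2.1.** *Let $\alpha,\alpha':\Pi\to\mathcal A$ be homomorphisms, $u\in\Pi$, and $B\le\Pi$. Suppose that $\alpha(u),\alpha'(u)$ have the same multiplier $\mu\in 2^{\mathbb Z}\setminus\{1\}$, that $\alpha(B),\alpha'(B)$ consist of translations, and that*
$$\|\alpha(wu^j)\|=\|\alpha'(wu^j)\|\qquad(w\in B,\ j\ge1).$$
*Then some $\mathcal A$-conjugate of $\alpha'$ agrees with $\alpha$ on $u$ and on $B$.*

*Proof.* Let $p,p'$ be the fixed points of $\alpha(u),\alpha'(u)$, and let $\tau,\tau':B\to\mathbb Z_3$ record the translations. The hypothesis says
$$\max\Big(1,\Big|p+\frac{\tau(w)}{1-\mu^j}\Big|\Big)=\max\Big(1,\Big|p'+\frac{\tau'(w)}{1-\mu^j}\Big|\Big).\tag{1}$$
Since $1-\mu^j\to0$ along $j=2\cdot3^n$, we get $|\tau(w)|=|\tau'(w)|$ for all $w$.

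If $\tau=0$, then by (1) either $p,p'\in\mathbb Z_3$ or $|p|=|p'|$. In both cases an element of $\mathcal A$ takes $p'$ to $p$, and we are done.

Otherwise choose $w_0$ maximizing $|\tau|$, and conjugate by a unit scaling so that $\tau'(w_0)=\tau(w_0)$. Given $w$, choose integers $n$ with $\tau(ww_0^{-n})\to0$. Then $\tau'(ww_0^{-n})\to0$, so $\tau'(w)=\tau(w)$.

The numbers $\tau(w_0^n)/(1-\mu^j)$ are dense in $\mathbb Q_3$. Choosing one in $-p+\mathbb Z_3$, we see from (1) that $p'-p\in\mathbb Z_3$. Conjugating by a translation finishes the proof. ∎

Let $\Gamma$ be free on $a,b$, and let $\Pi$ be the normal closure of $a^2,b^2,(ab)^3$. So $\Gamma/\Pi$ is dihedral of order 6. Let $\Gamma_0,\Gamma_1$ be the preimages of two different subgroups of order 2. The *meridians* of $\Gamma_i$ are its elements that are conjugate in $\Gamma$ to $a$ or $b$. Both kinds occur.

**Lemma 2.2.** *Let $u,v\in\Pi$, and suppose each is a sum of two meridians in $H_1(\Gamma_i)$ for both $i=0,1$. Let $B$ be generated by the commutators $[gug^{-1},v]$, $g\in\Pi$. There is a finite set*
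$$\mathcal T\subset\{wu^j: w\in B,\ j\ge1\}$$
*with the following property. If $\alpha_0,\alpha_1$ are $\lambda$-colourings of $\Gamma_0,\Gamma_1$ with $\|\alpha_0(x)\|=\|\alpha_1(x)\|$ for all $x\in\mathcal T$, then neither is primitive.*

*Proof.* The pairs $(\alpha_0,\alpha_1)$ with a primitive member form a compact set, and each condition $\|\alpha_0(x)\|\ne\|\alpha_1(x)\|$ is open. So it suffices to prove the conclusion assuming equality for *all* $x=wu^j$.

The maps $\alpha_i(u),\alpha_i(v)$ have multiplier $\mu=\lambda^2$. By Lemma 2.1 we may assume $\alpha_0=\alpha_1$ on $u$ and $B$. Let $p$ be the fixed point of $\alpha_i(u)$, and $q_i$ that of $\alpha_i(v)$. Then $\alpha_i([gug^{-1},v])$ is translation by
$$(1-\mu)^2\big(\alpha_i(g)p-q_i\big).$$
Taking $g=1$ gives $q_0=q_1$. Hence $\alpha_0(g)p=\alpha_1(g)p$ for all $g\in\Pi$, and the two actions of $\Pi$ agree on the orbit of $p$.

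If this orbit is $\{p\}$, then $p$ is the unique fixed point of $\alpha_i(\Pi)$. By normality it is fixed by $\alpha_i(\Gamma_i)$, so all meridians have the same image.

Otherwise the orbit has at least two points. Then $\alpha_0=\alpha_1$ on $\Pi$, and $\alpha_0(\Pi)$ has trivial centralizer in $\mathcal A$. Consider the $g\in\Gamma$ for which some $\Theta(g)\in\mathcal A$ satisfies
$$\alpha_0(gxg^{-1})=\Theta(g)\,\alpha_0(x)\,\Theta(g)^{-1}\qquad(x\in\Pi).$$
They form a subgroup containing $\Gamma_0$ and $\Gamma_1$, which is therefore all of $\Gamma$. Since $\Theta(g)$ is unique, $\Theta$ is a homomorphism extending both $\alpha_i$.

Now $\Theta(a),\Theta(b)$ have multiplier $\lambda\equiv-1\pmod 3$, so they become transpositions in $Q_1\cong S_3$. Hence $\Gamma\to Q_1$ kills $\Pi$. All meridians of $\Gamma_i$ agree modulo $\Pi$, so $\alpha_i$ is not primitive. ∎

## 3. A configuration in $S^4$

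We realize the inclusions $\Gamma_0\supset\Pi\subset\Gamma_1$ geometrically. Corners are smoothed without comment.

### The construction

On the round sphere $S^2$, measure longitude in $\mathbb R/6\mathbb Z$ and label the equatorial points $0,\dots,5$. Let $s_0$ be the half-turn about the axis through $0,3$, and $s_1$ the half-turn about the axis through $2,5$. Let $\kappa$ be the polar rotation adding 2 to longitude. These generate a dihedral group $G$ of order 6, with
$$s_1=\kappa s_0\kappa^{-1},\qquad s_1s_0=\kappa^2 .$$

Let $h_0,\dots,h_5,h_N,h_S$ be small congruent round discs about the six points and the two poles. Let $P$ be the complement of their interiors. Then $G$ acts freely on $P$, and $P/G$ is a disc with two holes, coming from the even and the odd $h_j$. Taking $a,b$ to be anticlockwise loops around these holes, we identify
$$\pi_1(P/G)=\Gamma,\qquad \pi_1(P/s_i)=\Gamma_i,\qquad\pi_1(P)=\Pi .$$

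Consider the sphere bundle $(P\times S^2)/G\to P/G$, where $G$ acts diagonally. For $0\le j\le5$, $x\in\partial h_j$ and $y\in S^2$, call the image of
$$\{(Rx,Ry): R\text{ a rotation about the axis through }j\}$$
a *horizontal circle*. The stabilizer of $h_j$ is generated by the half-turn about that axis. So horizontal circles are sections, and they trivialize the bundle over the boundaries of the two holes.

Glue in two copies of $D^2\times S^2$ so that the horizontal circles bound the *horizontal discs* $D^2\times\{\mathrm{pt}\}$. The result is a sphere bundle over a disc, hence $D^2\times S^2$, which we embed in $S^4$. Let $U$ be the union of the fibres over the centres of the two holes, co-oriented by $a,b$.

Define two disjoint submanifolds of $S^4$:

- $X_0$ is the image of $P\times h_0$, together with the horizontal discs bounded by circles in $(\partial h_0\cup\partial h_3)\times h_0$;
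- $X_1$ is the image of $P\times h_5$, together with the horizontal discs bounded by circles in $(\partial h_2\cup\partial h_5)\times h_5$.

Each $X_i$ is a disc bundle over the five-holed sphere $P/s_i$ with two holes filled. Thus $X_i$ is a 4-ball with two 1-handles. It meets $U$ in two fibre discs, which are boundary-parallel, and $\pi_1(X_i\setminus U)=\Gamma_i$ with the meridians of §2. Put $Y_i=\partial X_i$.

Let $Z\cong[-1,1]\times[0,1]$ be a thin band along the short equatorial segment from $\partial h_0$ to $\partial h_5$. Its six $G$-translates are disjoint. With $V=P\times[-1,1]$, we therefore have an embedding
$$V\times[0,1]=P\times Z\subset S^4\setminus U,$$
which meets $X_i$ exactly in $V\times\{i\}\subset Y_i$. We regard $V$ as a submanifold of both $Y_0$ and $Y_1$. On fundamental groups it induces the inclusions $\Pi\subset\Gamma_i$.

### Curves that are unknotted at both ends

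In the next two lemmas, discs in $Y_i$ are allowed to meet $U$.

**Lemma 3.1.** *There are disjoint oriented simple closed curves $c_0,c_1\subset\partial V$ such that:*

1. *$c_i$ bounds a disc in $Y_i$ meeting $V$ only in its boundary;*
2. *$c_0$ is also an unknot in $Y_1$;*
3. *each of $c_0,c_1$ is a sum of two meridians in $H_1(\Gamma_i)$ for both $i=0,1$.*

*Proof.* **A supply of discs.** Fix $i$. Let $h,h'$ be the two holes on the axis of $s_i$, let $\gamma\subset P$ be an embedded arc joining them, and let $\varepsilon=\pm1$. Write $y_{\pm1}=(\pm1,i)$ for the corners of $Z$ at its $i$th end.

Let $R_\theta$ be rotation through $\theta$ about the axis of $s_i$, in the sense that moves $y_\varepsilon$ away from $Z$. Then $R_{\theta_0}y_\varepsilon=s_iy_{-\varepsilon}$ for some $\theta_0$ slightly less than $\pi$. Let $\gamma_\theta$ be an isotopy of $\gamma$, supported near $\partial h\cup\partial h'$, that turns both ends by $R_\theta$. The strip
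$$\bigcup_{0\le\theta\le\theta_0}\gamma_\theta\times\{R_\theta y_\varepsilon\}$$
embeds in $Y_i$. It meets $V$ only in the two edges $\gamma\times\{\varepsilon\}$ and $s_i\gamma_{\theta_0}\times\{-\varepsilon\}$.

Each of the other two edges lies on a horizontal circle. The rest of that circle, $\theta_0-\pi\le\theta\le0$, lies in $\partial P\times[-1,1]$. Adding the two horizontal discs to the strip therefore gives a disc in $Y_i$ meeting $V$ exactly in its boundary. Call this boundary $c_i(\gamma,\varepsilon)$.

Up to a small homotopy, its projection to $P$ consists of $\gamma$, $s_i\gamma$, and the semicircles $\{R_\theta x:-\pi\le\theta\le0\}$ for $x\in\partial\gamma$. This has two consequences.

**(A)** Suppose $\gamma\cap s_i\gamma=\emptyset$, so that the projection is a simple closed curve. A rotation is clockwise at one end of its axis and anticlockwise at the other, and the curve traverses the two semicircles in opposite $\theta$-directions. So $h$ and $h'$ lie on the same side of it. Changing $\varepsilon$ changes that side. Thus the curves $c_i(\gamma,\pm1)$ are isotopic in $V$ to the two boundary curves, placed in $P\times\{0\}$, of an annular neighbourhood of $h\cup\gamma\cup h'\cup s_i\gamma$.

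**(B)** Changing $\gamma$ rel endpoints by a cycle $z$ changes the homology class of $c_i(\gamma,\varepsilon)$ by $z-s_iz$.

**Choice of $c_0$.** Let $\ell\subset P$ follow the equator, passing south of $h_1,h_4$ and north of the other four equatorial holes. Let $\gamma$ run from $h_0$ to $h_3$, just south of the equator at longitudes in $(0,\frac32)$ and just north at longitudes in $(\frac32,3)$.

Then $\gamma\cap s_0\gamma=\emptyset$, and $\ell$ is one of the two curves in (A). Fix $\varepsilon$ so that $c_0=c_0(\gamma,\varepsilon)$ is isotopic to $\ell$.

Reflection in the vertical plane through $1,4$ preserves $\ell$ up to isotopy and conjugates $s_0$ to $s_1$. Applying (A) to the reflected arc shows that $\ell$ is an unknot in $Y_1$ too. This proves (2).

**Choice of $c_1$.** For an arc $\beta$ from $h_2$ to $h_5$, the curve $c_1(\beta,\varepsilon)$ misses $c_0$ provided $\beta$ misses $\gamma$ and $s_1s_0\gamma=\kappa^2\gamma$. The arcs $\gamma,\kappa\gamma,\kappa^2\gamma$ are disjoint: where two share a longitude, they lie on opposite sides of the equator. So we may start with $\beta=\kappa\gamma$.

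Write $e_j=[\partial h_j]\in H_1(P)$. By (A), the class of $c_1(\beta,\varepsilon)$ is $\pm(e_1+e_4+e_S)$ or $\pm(e_0+e_3+e_N)$. In the first case keep $\beta$.

In the second case, band-sum $\beta$ with the boundary of a neighbourhood of $h_0\cup\gamma\cup h_3$, avoiding $\kappa^2\gamma$. The complement of the three arcs in $P$ is connected, so the band may leave either side of $\beta$. We can therefore change $\beta$ by either sign of $e_0+e_3$. Since $s_1(e_0+e_3)=e_4+e_1$, (B) shows that one choice gives the class $\pm(e_1+e_4+e_N)$. Let $c_1$ be the resulting curve.

Also $[c_0]=\pm(e_1+e_4+e_N)$. For both $i$, the five boundary circles of $P/s_i$ are two meridians and the images of $\partial h_1,\partial h_4,\partial h_N$. Moreover $e_S$ and $e_N$ have the same image. So (3) holds for suitable orientations. ∎

Let $u,v\in\Pi$ represent $c_0,c_1$, and let $\mathcal T$ be given by Lemma 2.2.

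**Lemma 3.2.** *There is a link $\eta\subset\operatorname{int}V$ whose components represent the elements of $\mathcal T$ up to conjugacy, and which bounds disjoint discs in $Y_0$ and also in $Y_1$.*

*Proof.* The curve $\ell$ is an unknot in both $Y_i$. Its two Seifert framings agree, because their difference is the normal Euler number of a sphere in $S^4$, made from $\ell\times[0,1]$ and two discs. Take parallel copies of $\ell$ with this framing and replace them by $(j,1)$-cables. This realizes any finite list of powers $u^j$ by a link that is trivial in both $Y_i$.

It remains to multiply a component by $[gug^{-1},v]^{\pm1}$ without changing either link type. Take a small ball meeting that component in an unknotted arc. Join it to thin solid torus neighbourhoods of $c_0$ and $c_1$ in $V$ by disjoint tubes missing the link. Choose the tubes so that the resulting loops represent $gug^{-1}$ and $v$.

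The union is a copy of $(D^2\setminus\text{two discs})\times I$. The curves $c_0,c_1$ encircle the two missing columns, and the link meets it in one vertical arc. Replace this arc by the graph of a loop representing the required commutator.

In $Y_i$, a thickening of the disc in Lemma 3.1(1) fills in one column. The loop then becomes null-homotopic, so the new arc is isotopic to the old one, rel endpoints and away from the rest of the link. ∎

## 4. A surface with test annuli

Let $M_K$ denote zero surgery on $K$. Let $\mathbb Q^\lambda$ be the rank one rational local system on which meridians act by $\lambda$. A colouring *detects* an annulus if the images of its two boundary curves have different norms. We use the same term for a pair of colourings when the boundary curves lie in two link complements.

**Proposition 4.1.** *There are an integer $k\ge2$, a knot $K$, a smooth surface $F\subset B^4$ of genus $k-1$ with boundary $K$, and finitely many disjoint smooth properly embedded annuli in $B^4\setminus F$, such that:*

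1. *the boundary curves of the annuli form an unlink in $S^3$;*
2. *$K$ is a connected sum of $k$ copies of $6_1\#-6_1$;*
3. *every primitive colouring of $K$ detects at least one annulus.*

*Proof.* **Step 1: cutting $X_i$ down to a ball.** The link $\eta$ and its spanning discs lie in a ball in $Y_i$. So we can choose cocores for the two 1-handles of $X_i$ whose boundary spheres $\Sigma$ miss them.

The discs $U\cap X_i$ are parallel to disjoint discs $\Delta\subset Y_i$, which we take transverse to $\Sigma$ and $\eta$. If $\Delta\cap\Sigma$ contains circles, join an outermost one to $\partial\Delta$ by an arc in $\Delta$ whose interior misses $\Sigma\cup\eta$. A finger move of $\Sigma$ along this arc turns the circle into an arc. These isotopies fix $\eta$, and we carry its spanning discs along. So we may assume that $\Delta\cap\Sigma$ consists of arcs.

After moving the cocores by an isotopy fixed on $Y_i$, we may also assume that $U\cap X_i$ is $\Delta$ pushed into a collar in which the cocores are vertical. Cutting along the cocores gives
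$$X_i=B_i\cup(\text{two 1-handles }D^3\times I),$$
where $B_i$ is a 4-ball. Here $U$ meets each 1-handle in a product $T\times I$, with $T$ a trivial tangle. It meets $B_i$ in boundary-parallel discs, one for each component of $\Delta\setminus\Sigma$.

Thus $L_i=U\cap\partial B_i$ is an unlink, say with $k_i+1\ge2$ components, and $\pi_1(\partial B_i\setminus L_i)=\pi_1(B_i\setminus U)$. The link $\eta$ bounds disjoint discs in $\partial B_i$ away from the feet of the handles.

**Step 2: testing colourings of the unlinks.** Between $B_0$ and $B_1$ we have the annuli $\eta\times[0,1]$. Each loop $\zeta\subset D^3\setminus T$, in any of the four 1-handles, gives a further annulus $\zeta\times I$.

Suppose a pair of $\lambda$-colourings $(\alpha_0,\alpha_1)$ of $L_0,L_1$ detects none of these annuli. The two feet of a 1-handle of $X_i$ give two colourings of $\pi_1(D^3\setminus T)$. If $T$ is nonempty, apply Lemma 2.1 to a meridian and the kernel of linking number with $T$. It shows that these two colourings are conjugate. This is also true, trivially, if $T$ is empty.

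By van Kampen's theorem, $\alpha_i$ therefore extends to a colouring of $\pi_1(X_i\setminus U)=\Gamma_i$. Since the annuli $\eta\times[0,1]$ are not detected, Lemma 2.2 shows that neither $\alpha_i$ is primitive.

By compactness, finitely many loops $\zeta$ suffice for this conclusion. After crossing changes, which preserve their homotopy classes, those in each $D^3$ form an unlink in $D^3$. We now have finitely many disjoint annuli, missing $U$, whose boundaries form an unlink in each $\partial B_i$. Every pair of $\lambda$-colourings with a primitive member detects one of them.

**Step 3: turning the unlinks into knots.** Since $6_1$ is a two-bridge knot, its half-spun disc exhibits $6_1\#-6_1$ as a band sum of a two-component unlink. So attaching $k_i$ oriented bands to $L_i$ produces
$$K_i=\#^{k_i}(6_1\#-6_1).$$
Take the bands thin and disjoint from the boundaries of the annuli. Put the trace of these band moves in a collar inside $\partial B_i$, and extend the annuli across the collar as products.

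For each band take a small transverse disc, with boundary $\delta$ encircling the band. Let $\delta'$ bound a smaller subdisc missing the band. Push the annulus between $\delta$ and $\delta'$ to a level of the collar on the $L_i$ side of the saddles, keeping its boundary at the $K_i$ level. It then misses the trace. Add these annuli to our collection. The boundary curves still form an unlink.

The exterior of the trace is obtained from either end by attaching 2-handles. From the $K_i$ end they are attached along the curves $\delta$ (Gompf–Stipsicz, *4-Manifolds and Kirby Calculus*, §6.2).

A colouring of $K_i$ detecting none of the new annuli kills every $\delta$, since $\delta'$ is null-homotopic. It therefore extends over the exterior of the trace, and restricts to a colouring of $L_i$ with the same image. By Step 2, every pair of $\lambda$-colourings of $K_0,K_1$ with a primitive member detects some annulus.

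**Step 4: joining the ends.** Put $k=k_0+k_1$. The two traces and $U\setminus\operatorname{int}(B_0\cup B_1)$ form a connected surface with two boundary components. Its Euler characteristic is
$$4-(k+2)-k=2-2k,$$
so its genus is $k-1$.

Remove a thin 4-dimensional neighbourhood of an arc on this surface joining its two boundary components. What remains is a genus $k-1$ surface $F\subset B^4$ whose boundary $K$ is the connected sum of the two knots. Properties (1) and (2) hold. A primitive colouring of a connected sum is primitive on some summand, which gives (3). ∎

Since $6_1$ has Alexander polynomial $(t-2)(2t-1)$, we have
$$\dim H^1(M_K;\mathbb Q^\lambda)=2k.$$
Applying compactness to (3) gives an integer $r_0$ with the following property.

> **(∗)** For every primitive colouring of $K$, there are an annulus and an $r\le r_0$ such that exactly one boundary curve of the annulus has trivial image in $Q_r$.

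## 5. Satellite operations along annuli

Let $E(J)$ be the exterior of a knot $J$. *Infection* by $J$ along an unknotted curve replaces a tubular neighbourhood of the curve by $E(J)$, exchanging meridians and longitudes. Infection along an unlink turns $S^3$ into $S^3$.

**Lemma 5.1.** *Let $K$ bound a smooth surface $F\subset B^4$. Let $A_1,\dots,A_m\subset B^4\setminus F$ be disjoint smooth properly embedded annuli whose boundary curves $\eta_i,\eta_i'$ form an unlink. Let $K'$ be obtained from $K$ by infection by $J_i$ along $\eta_i$, and by its mirror image along $\eta_i'$, for all $i$. Then $g_4(K')\le g(F)$.*

*Proof.* Write $S^4=B^4\cup B_{\rm out}$. Cap off the annuli with standard discs in $B_{\rm out}$. This gives disjoint 2-spheres with neighbourhoods $S^2\times D^2$.

For a knot $J$, consider
$$N_J=B^4\cup(E(J)\times I)\cup B^4\ \subset\ B^4\cup(S^3\times I)\cup B^4=S^4 .$$
This is the exterior of the circle $J\subset S^4$, framed by its Seifert framing and the $I$-direction. For the unknot $O$, it is $S^2\times D^2$, decomposed according to $S^2=\text{disc}\cup\text{annulus}\cup\text{disc}$.

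Circles in $S^4$ are isotopic, and Seifert framings all induce the bounding spin structure on the circle. So $J$ and $O$ are isotopic as framed circles. Hence $N_J\cong N_O$ compatibly with the identification of their boundaries. Replacing the $i$th copy of $S^2\times D^2$ by $N_{J_i}$, for all $i$, therefore gives $S^4$ again.

This new $S^4$ is a union $B'\cup B'_{\rm out}$. Here $B'$ is $B^4$ with each $A_i\times D^2$ replaced by $E(J_i)\times I$. It contains $F$, and $(\partial B',\partial F)=(S^3,K')$.

The exterior of the standard discs in $B_{\rm out}$ is a boundary connected sum of collars $(D^2\times S^1)\times[0,1]$. To form $B'_{\rm out}$ we glue each collar, along $(D^2\times S^1)\times\{0\}$, to a solid torus in the boundary of a 4-ball. So $B'_{\rm out}$ is a smooth 4-ball. By the disc theorem of Palais and Cerf, its complement $B'$ is diffeomorphic to $B^4$. ∎

For a homomorphism $\phi$ from the group of a closed oriented 3-manifold $M$ to a finite group $Q$, let $\rho(M,\phi)$ be the von Neumann $\rho$-invariant. We use its standard property (Cochran–Orr–Teichner, *Ann. of Math.* 157 (2003), §5). If $W$ is a compact oriented topological 4-manifold over $Q$, then
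$$\rho(\partial W,\phi)=|Q|^{-1}\operatorname{sign}(W;\mathbb CQ)-\operatorname{sign}(W).\tag{2}$$

Suppose $M'$ is obtained from $M$ by infection by $J$ along $\eta$. Pull $\phi$ back by the map $M'\to M$ that collapses $E(J)$ to a solid torus. If $\phi(\eta)$ has order $o$, then
$$\rho(M',\phi)-\rho(M,\phi)=\frac1o\sum_{\omega^o=1}\sigma_J(\omega),\tag{3}$$
where $\sigma_J$ is the Levine–Tristram signature.

This known formula needs no assumption on the homology class of $\eta$, as its usual proof shows. The manifold $M_J$ bounds a 4-manifold $W_J$ with group $\mathbb Z$, signature zero and twisted signatures $\sigma_J(\omega)$. Glue $W_J$ to $M\times I$, identifying the surgery solid torus with a neighbourhood of $\eta\times\{1\}$. This gives a cobordism from $M$ to $M'$. The solid torus maps isomorphically on $\pi_1$ to $W_J$. By Mayer–Vietoris, the intersection form of the cobordism, twisted or not, is that of $W_J$ plus a zero form. Now (2) gives (3).

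## 6. Proof of the Theorem

### The knot and the upper bound

Let $K_\#=K_*\#(\#^NK)$, with $K$ from Proposition 4.1. Boundary connected sum gives a surface for $K_\#$ of genus $h+N(k-1)$. Its complement contains $N$ copies of the test annuli. List their boundary pairs as $(\eta_i,\eta'_i)$, $1\le i\le m$.

Put $M=M_{K_\#}$, and suppose $\pi_1M$ has $e$ generators. Let $q=|Q_{r_0}|$ and
$$C=4Nk+e+\max|\rho(M,\phi)|,$$
where the maximum is over the finitely many $\phi:\pi_1M\to Q_r$ with $r\le r_0$.

Let $J$ be a twist knot with Seifert matrix $\begin{pmatrix}1&1\\0&n\end{pmatrix}$, where $n>0$. Its Alexander polynomial $n(t-1)^2+t$ has no positive real root. Take $n$ so large that $|1-\omega|^2>1/n$ for every $q$th root of unity $\omega\ne1$. For all such $\omega$ we then have $\sigma_J(\omega)=2$ and $\Delta_J(\omega)\ne0$.

Choose positive integers $n_1,\dots,n_m$ with
$$\frac{2n_i}{q}>C+2\sum_{j<i}n_j .\tag{4}$$
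Let $J_i=\#^{n_i}J$, and form $K'$ from $K_\#$ as in Lemma 5.1. That lemma gives
$$g_4(K')\le Nk-N+h.$$

Infection by $J_i$ with winding number $w$ adds $\mathrm{Bl}_{J_i}(t^w)$ to the Blanchfield form (Livingston–Melvin, *Abelian invariants of satellite knots*). The two ends of an annulus have the same winding number and contribute opposite forms. Since $K$ is slice, $K'$ is algebraically concordant to $K_*$.

### The lower bound

Put $M'=M_{K'}$, and let $f:M'\to M$ be the collapse map. We need two facts about it.

First, consider a homomorphism $\pi_1M'\to\mathrm{Aff}(\mathbb Q)$ giving meridians multiplier $\lambda$. It is abelian on each inserted knot group, because $\Delta_{J_i}(\lambda^w)\neq0$. So it factors through $f_*$, and $H^1(M';\mathbb Q^\lambda)=H^1(M;\mathbb Q^\lambda)$. This space has dimension $2Nk+d$, where
$$d=\dim H^1(M_{K_*};\mathbb Q^\lambda)\le2h.$$
By symmetry of the Alexander module, $d$ is the same for both values of $\lambda$.

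Second, let $\phi:\pi_1M\to Q_r$ with $r\le r_0$. No $q$th root of unity is a root of any $\Delta_{J_i}$. By Mayer–Vietoris, $f$ is therefore a homology isomorphism with coefficients $\mathbb CQ_r$. In particular,
$$\dim H_1(M';\mathbb CQ_r)\le e|Q_r|.\tag{5}$$

Now suppose that $K'$ bounds a homotopy-ribbon surface $F'$ of genus $g<Nk-h$. It has a normal bundle (Freedman–Quinn, *Topology of 4-Manifolds*, §9.3). Trivialize it so that curves on a parallel copy of $F'$ are null-homologous in the exterior. Glue $H\times S^1$ to the exterior along $F'\times S^1$, where $H$ is a handlebody with $\partial H=F'\cup D^2$.

The resulting 4-manifold $W$ satisfies
$$\partial W=M',\qquad H_1(W)=\mathbb Z,\qquad\chi(W)=2g,\qquad \pi_1M'\twoheadrightarrow\pi_1W .$$
By the last property, $H_3(W)\cong H^1(W,M')=0$ with any local coefficients. In particular $b_2(W)=2g$.

**A primitive colouring extends over $W$.** Let $b_\lambda=\dim H^1(W;\mathbb Q^\lambda)$. The Euler characteristic gives $\dim H_2(W;\mathbb Q^\lambda)=2g+b_{1/\lambda}$. With coefficients $\mathbb Q^\lambda$, the exact sequence
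$$0\to H^1(W)\to H^1(M')\to H^2(W,M')\cong H_2(W)$$
then yields
$$b_\lambda+b_{1/\lambda}\ge2Nk+d-2g>2h+d\ge2d .$$

So for one value of $\lambda$, some nonzero class in $H^1(W;\mathbb Q^\lambda)\subset H^1(M;\mathbb Q^\lambda)$ vanishes on the group of $K_*$. It is represented by a homomorphism $\alpha:\pi_1W\to\mathrm{Aff}(\mathbb Q)$ with no global fixed point. We may assume that, in the induced action of $\pi_1M$, the group of $K_*$ fixes $0$.

The group $\pi_1W$ is finitely generated and $\lambda$ is a 3-adic unit. So we can rescale to make all translation parts lie in $\mathbb Z_3$, with at least one a unit. The image of $\alpha$ in $Q_1$ then contains $z\mapsto-z$ and an element moving $0$, so it is nonabelian.

Because $\pi_1M'\to\pi_1W$ is onto, the induced colouring of $K_\#$ has this same image and is primitive. This is the step that fails for a general surface. The colouring is abelian on the group of $K_*$, so it is primitive on one of the copies of $K$.

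**The signature contradiction.** By (∗), there is $r\le r_0$ such that the reduction $\phi:\pi_1W\to Q_r$ gives different orders to $\eta_i$ and $\eta_i'$ for some $i$. Write $o_i,o_i'$ for the orders of the $i$th pair. They all divide $q$. By (3),
$$\rho(M',\phi)=\rho(M,\phi)+\sum_{i=1}^m 2n_i\Big(\frac1{o_i'}-\frac1{o_i}\Big).$$
A nonzero $i$th term has absolute value between $2n_i/q$ and $2n_i$. Applying (4) to the last nonzero term gives
$$|\rho(M',\phi)|>4Nk+e .$$

On the other hand, $H_1(M';\mathbb CQ_r)$ surjects onto $H_1(W;\mathbb CQ_r)$. So (5) and the Euler characteristic give
$$\dim H_2(W;\mathbb CQ_r)\le(2g+e)|Q_r|.$$
By (2),
$$|\rho(M',\phi)|\le(2g+e)+2g<4Nk+e .$$
This is a contradiction. Hence $g_{hr}(K')\ge Nk-h$. ∎
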